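\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Semi-greedy bases and absolute retracts]{A space with a semi-greedy basis and a compact convex set which are not absolute retracts}
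\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a quasi-Banach space which has a semi-greedy Markushevich basis and is not an absolute retract. It is therefore not homeomorphic to any Banach space, and Kadets' theorem does not extend to quasi-Banach spaces. In contrast, every quasi-Banach space with a quasi-greedy basis is homeomorphic to $\ell_2$. The same method produces a compact convex subset of a quasi-Banach space which is not an absolute retract. This solves the absolute retract problem for compact convex sets in the negative.
\end{abstract}
\maketitle

\section{Introduction}

A greedy algorithm approximates a vector by using the positions of its largest coefficients. The thresholding algorithm keeps those coefficients, and a basis is quasi-greedy when this procedure converges. The Chebyshev algorithm replaces them by optimal ones, and a basis is semi-greedy when the resulting error is comparable to the best $m$-term error. See \cite{AABW,AAT} for the general theory.

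In Banach spaces, semi-greedy bases are the same as almost greedy bases, and in particular they are quasi-greedy. This was proved for Schauder bases in \cite{DKK,Berna19} and for Markushevich bases in \cite{BL}. It remains true for Schauder bases of quasi-Banach spaces \cite{BCH}. Bern\'a \cite{Berna} recently found a semi-greedy Markushevich basis of a quasi-Banach space which is not quasi-greedy; see \cite{AABB,ABM} for related examples. His result concerns one algorithm and one basis. It leaves open whether a space with a semi-greedy basis must have some other basis which is quasi-greedy, or at least some approximation method which depends continuously on the data and converges uniformly on compact sets.

The last question leads to a much older one. Klee \cite{Klee} called a convex set \emph{admissible} if, on each of its compact subsets, the identity can be uniformly approximated by continuous maps into finite-dimensional parts of the set. This holds whenever the set is an absolute retract. In the locally convex case the picture is complete. Metrizable convex sets are absolute retracts (Dugundji \cite{Dugundji}), separable infinite-dimensional Banach spaces are homeomorphic to $\ell_2$ (Kadets \cite{Kadets}), and infinite-dimensional metrizable compact convex sets are homeomorphic to the Hilbert cube (Keller \cite{Keller}). In 1994 Cauty \cite{Cauty} constructed a metric linear space which is not an absolute retract. To the best of our knowledge, two main cases have remained open since then.
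\begin{itemize}
\item Is every separable infinite-dimensional quasi-Banach space homeomorphic to $\ell_2$? See \cite{Kalton,AK} for the background.
\item Is every compact convex subset of a metric linear space an absolute retract? See \cite{West,BCZ}.
\end{itemize}
We answer all these questions in the negative.

Let us describe the construction. As in Cauty's work, we start from Dranishnikov's cell-like map of a sphere onto an infinite-dimensional compactum $K$. We put a topology on the finitely supported measures on $K$, and we show that a finite-dimensional approximation of $x\mapsto\delta_x$ would give an approximate right inverse of the cell-like map, which cannot exist. The new ingredient is a statement about open covers, Theorem~\ref{thm:thin}, which involves no linear structure. It rests on the fact that a measure with arbitrarily many atoms can be continuously averaged to one point of the sphere, provided that for every $n$ its support is covered by $A_n$ balls of radius $r_n$. The numbers $A_n$ may grow as fast as we wish, but they must be fixed before the radii.

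A very small loss of convexity is enough to obtain such bounds. If the $i$th term of a decomposition is charged the weight $1+\log i$, then a bounded vector is essentially carried by a bounded number of terms, whatever the radii are. We apply this to a variant of the Lipschitz free $p$-spaces of \cite{AK,AACD}. We then realize the resulting space as a retract of a permutation invariant sequence space. This step uses almost additive functionals on $\ell_1$, in the spirit of Ribe \cite{Ribe}, which vanish on pairs of opposite coordinates. Semi-greediness then follows by the transfer argument of \cite{Berna}. For the compact convex set we also use an idea going back to Roberts \cite{Roberts}, namely that the diffuse part of a measure can be made to collapse.

Our main results are the following.

\begin{theorem}\label{thm:main}
There is a quasi-Banach sequence space $X\subset\ell_1$, with a permutation invariant quasi-norm and an equivalent $p$-norm for every $0<p<1$, which has the following properties.
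\begin{enumerate}
\item The unit vectors form a normalized, $M$-bounded, semi-greedy Markushevich basis of $X$.
\item There are a compact set $H\subset X$ and $\eps_0>0$ such that
\[
 \sup_{x\in H}\norm{x-b(a(x))}\ge\eps_0
\]
for every $n$ and all continuous maps $a:H\to\R^n$ and $b:\R^n\to X$.
\item $X$ is not an absolute retract. Hence it is not homeomorphic to a Banach space, or to any convex subset of a locally convex space.
\item $X$ is not homeomorphic to any quasi-Banach space with a quasi-greedy basis or with a Schauder basis.
\end{enumerate}
\end{theorem}

Part (2) says that the nonlinear widths of $H$, in the sense of \cite{DHM}, do not tend to zero. Quasi-greedy bases behave in the opposite way, even though they need not be Schauder bases in any order \cite{AABB}.

\begin{theorem}\label{thm:qg}
Every quasi-Banach space with a quasi-greedy basis is an absolute retract and is homeomorphic to $\ell_2$.
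\end{theorem}

\begin{theorem}\label{thm:convex}
There is a quasi-Banach space, with an equivalent $p$-norm for every $0<p<1$, which contains a nonempty compact convex set that is not an absolute retract. In particular, this set is infinite-dimensional and is not homeomorphic to the Hilbert cube.
\end{theorem}

Section~\ref{sec:prelim} fixes the terminology and states the published results that we use. Section~\ref{sec:thin} proves the theorem on covers. Section~\ref{sec:log} constructs a first quasi-Banach space which is not an absolute retract, and Section~\ref{sec:sg} passes from it to a space with a semi-greedy basis. Theorems~\ref{thm:qg} and~\ref{thm:main} are proved in Section~\ref{sec:qg}. Theorem~\ref{thm:convex} is proved in Section~\ref{sec:convex}, which depends only on Sections~\ref{sec:prelim} and~\ref{sec:thin}. Section~\ref{sec:further} records some consequences.

\section{Preliminaries and notation}\label{sec:prelim}

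Scalars are real; see Remark~\ref{rem:complex} for the complex case. We write $t^+=\max\{t,0\}$ and $t^-=(-t)^+$, and we use the same notation coordinatewise for sequences. Balls are closed. The \emph{order} of a cover is the largest number of its members having a common point.

\subsection{Quasi-Banach spaces}

The \emph{modulus of concavity} of a quasi-norm is the least $\kappa$ such that $\norm{x+y}\le\kappa(\norm x+\norm y)$. By the Aoki--Rolewicz theorem \cite{KPR}, a quasi-norm with $\kappa\le2^{1/p-1}$ is equivalent to a $p$-norm, that is, to a quasi-norm whose $p$th power is subadditive.

Twice we shall define a quasi-norm as an infimum over decompositions, where the $i$th term has weight $1+\log i$. The weights $1+\theta\log i$, with $\theta>0$, give an equivalent quasi-norm, and
\begin{equation}\label{eq:weights}
 1+\theta\log(ki)\le(1+\theta\log k)(1+\theta\log i)\qquad(k,i\in\N).
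\end{equation}
Interlacing two decompositions therefore shows that the modulus of concavity for these weights is at most $1+\theta\log2$. Since $\theta$ is arbitrary, such a space has an equivalent $p$-norm for every $p<1$.

\subsection{Greedy-type bases}

A \emph{Markushevich basis} of a quasi-Banach space $W$ is a biorthogonal system $(e_n,e_n^*)_{n\in\N}$ whose vectors have dense span and whose functionals separate points. When discussing greedy algorithms we assume that both $(e_n)$ and $(e_n^*)$ are bounded, that is, that the basis is seminormalized and $M$-bounded. Then $x\mapsto\widehat x=(e_n^*(x))_n$ is a bounded operator into $c_0$.

A finite set $A$ is a \emph{greedy set} of $x$ if $|e_n^*(x)|\ge|e_k^*(x)|$ for $n\in A$ and $k\notin A$. Put $P_Ax=\sum_{n\in A}e_n^*(x)e_n$, and let $\sigma_m(x)$ be the distance from $x$ to the linear combinations of at most $m$ basis vectors. The basis is \emph{quasi-greedy} if $\norm{P_Ax}\le C\norm x$, and \emph{semi-greedy} if
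\[
 \dist\bigl(x,\spn\{e_n:n\in A\}\bigr)\le C\sigma_{|A|}(x),
\]
for some $C$, all $x$, and all greedy sets $A$ of $x$. By \cite[Theorem~4.13]{AABW}, for every quasi-greedy basis there is $C$ such that
\begin{equation}\label{eq:tqg}
 \min_{n\in A}|e_n^*(x)|\;\Big\|\sum_{n\in A}\operatorname{sign}(e_n^*(x))e_n\Big\|\le C\norm x
\end{equation}
for all $x$ and all nonempty greedy sets $A$ of $x$.

\subsection{Absolute retracts}

A metrizable space $C$ is an \emph{absolute retract} if every continuous map into $C$ from a closed subset of a metric space extends continuously to the whole space. Convex subsets of locally convex spaces have this extension property \cite{Dugundji}. A separable, complete, infinite-dimensional metric linear space which is an absolute retract is homeomorphic to $\ell_2$ \cite{DT}.

A map is \emph{$D$-simple} if it has the form $x\mapsto\sum_{i=1}^kc_i(x)v_i$, where $v_i\in D$ and $(c_i)$ is a continuous partition of unity. The following lemma is standard.

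\begin{lemma}\label{lem:simple}
Let $C$ be a convex subset of a quasi-Banach space, let $D$ be dense in $C$, and let $f:H\to C$ be a continuous map on a compact metric space. Each of the following conditions implies the next.
\begin{enumerate}
\item[(a)] $C$ is an absolute retract.
\item[(b)] $f$ is a uniform limit of maps $b\circ a$, where $a:H\to\R^n$ and $b:a(H)\to C$ are continuous and $n$ may vary.
\item[(c)] $f$ is a uniform limit of $D$-simple maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). Embed $H$ in $[0,1]^\N$ and extend $f$ to a continuous $F:[0,1]^\N\to C$. If $\pi_n$ is the projection onto the first $n$ coordinates, then $F\circ\pi_n\to f$ uniformly on $H$. This gives (b).

For the second implication we use a $p$-norm. Given $\eta>0$, the compact set $a(H)\subset\R^n$ has a finite open cover $(O_i)$ of order at most $n+1$ such that each $b(O_i)$ lies within $\eta$ of a point $v_i\in D$. If $(c_i)$ is a subordinate partition of unity, then $\sum_i(c_i\circ a)v_i$ is uniformly within $(n+1)^{1/p}\eta$ of $b\circ a$.
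\end{proof}

\subsection{Dranishnikov's compactum}

Let $\Sp$ be the unit sphere of $\R^8$. A continuous surjection $\varphi$ defined on $\Sp$ is \emph{cell-like} if every neighborhood $U$ of a fibre contains a neighborhood of that fibre which is contractible in $U$; see \cite{Lacher}. The next theorem is due to Dranishnikov \cite{Dranishnikov}, and it uses a theorem of Edwards \cite{Walsh}.

\begin{theorem}\label{thm:dran}
There is a cell-like map $\varphi$ from $\Sp$ onto a compact metric space $(K,d)$ of infinite covering dimension.
\end{theorem}

We fix $\varphi$ and $K$ for the rest of the paper. For $u,v\in\Sp$ put $d(u,v)=d(\varphi(u),\varphi(v))$. \emph{Distances, diameters and balls in $\Sp$ always refer to this continuous pseudometric, while continuity refers to the usual topology of $\Sp$.} Only two consequences of Theorem~\ref{thm:dran} will be needed.

\begin{lemma}\label{lem:dran}
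\begin{enumerate}
\item[(a)] For every $\eps>0$ there is $\eta>0$ with the following property. Every continuous map from the boundary of a simplex into $\Sp$, with image of diameter at most $\eta$, extends over the simplex with image of diameter at most $\eps$.
\item[(b)] There is $\eps_*>0$ such that no continuous $h:K\to\Sp$ satisfies $d(\varphi(h(x)),x)\le\eps_*$ for all $x\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in K$, take an open set $V_x\supset\varphi^{-1}(x)$ which is contractible in the preimage of the ball of radius $\eps/2$ about $x$. The open sets $K\setminus\varphi(\Sp\setminus V_x)$ cover $K$. Any $\eta$ smaller than a Lebesgue number of this cover satisfies (a).

Suppose that (b) fails. For every $\eps>0$, take $h$ with $d(\varphi(h(x)),x)\le\eps$, and take a finite open cover of $\Sp$ of order at most $8$ by sets of diameter at most $\eps$. Its preimage under $h$ is an open cover of $K$ of order at most $8$ and mesh at most $3\eps$. Hence $\dim K\le7$, a contradiction.
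\end{proof}

Let $\M$ be the space of finitely supported signed measures on $K$, with total variation norm $\norm\cdot_1$. Let $\M^+$ be its positive cone, and put $\Q=\{\nu\in\M^+:\norm\nu_1\le1\}$. For $L>0$, let $\LL(L)$ be the set of $L$-Lipschitz functions $f:K\to[-1,1]$, and define
\[
 |\mu|_L=\sup\{|\mu(f)|:f\in\LL(L)\},\qquad\text{where }\mu(f)=\int f\,d\mu.
\]
This is a norm on $\M$, with $|\mu|_L\le\norm\mu_1$ and $|\delta_x-\delta_y|_L\le Ld(x,y)$. Moving atoms to a fine finite net of $K$ shows that $\Q$ is totally bounded for $|\cdot|_L$.

\section{Thin covers}\label{sec:thin}

Suppose that positive integers $(A_n)_{n\ge1}$ and positive numbers $(r_n)_{n\ge0}$ are given. Let $(U_s)_{s\in S}$ be an open cover of $K$ indexed by a finite set $S\subset K$; empty members are allowed. We call the cover \emph{thin} if, for every $x\in K$, the set
\[
 S_x=\{s\in S:x\in U_s\}
\]
lies in the ball of radius $r_0$ about $x$ and, for every $n\ge1$, can be covered by $A_n$ balls of radius $r_n$. The last condition is automatic when $A_n\ge|S|$.

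\begin{theorem}\label{thm:thin}
For every sequence of positive integers $A_n\to\infty$ there are positive numbers $(r_n)_{n\ge0}$ for which $K$ has no thin cover.
\end{theorem}

Let $\PP_B$ be the set of probability measures on $\Sp$ supported on at most $B$ points, with the weak$^*$ topology. It is compact and metrizable, being a continuous image of the product of $\Sp^B$ and a simplex. We first average a bounded number of points.

\begin{lemma}\label{lem:average}
Given $B\in\N$ and $\eps>0$, there are $\eta>0$ and a continuous map
\[
 b:D=\{\mu\in\PP_B:\diam\supp\mu\le\eta\}\longrightarrow\Sp
\]
such that $\dist(b(\mu),\supp\mu)\le\eps$ for all $\mu\in D$.
\end{lemma}

\begin{proof}
Polynomials of degree at most $2B$ interpolate arbitrary data on any $2B$ points of $\R^8$. Thus the moments of degree at most $2B$ embed $\PP_B$ in some $\R^m$, where $m$ depends only on $B$. Choose $\eps/2=\eps_m\ge\dots\ge\eps_0>0$ so that Lemma~\ref{lem:dran}(a) holds with $\eps_k$ and $3\eps_{k-1}$ in place of $\eps$ and $\eta$. Put $\eta=\eps_0$.

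The set $D$ is closed in $\PP_B$, and it is covered by the relatively open sets $\{\mu\in D:\dist(z,\supp\mu)<\eta\}$, $z\in\Sp$. Take a finite open refinement $(O_i)$ of order at most $m+1$, and points $z_i$ such that $\dist(z_i,\supp\mu)<\eta$ for $\mu\in O_i$. The nerve of $(O_i)$ has dimension at most $m$. Send its $i$th vertex to $z_i$.

The endpoints of an edge have images at distance at most $3\eps_0$, so the map extends over each edge with image of diameter at most $\eps_1$. Suppose that $k\ge2$ and that all $(k-1)$-simplices have images of diameter at most $\eps_{k-1}$. Any two facets of a $k$-simplex meet, so its boundary has image of diameter at most $2\eps_{k-1}$. We can therefore extend over it with diameter at most $\eps_k$. In this way we obtain a map from the nerve into $\Sp$ under which every simplex has image of diameter at most $\eps/2$.

Let $b$ be the composition of this map with the map of $D$ into the nerve given by a partition of unity subordinate to $(O_i)$. Then $b(\mu)$ is within $\eps/2$ of some $z_i$ with $\mu\in O_i$, and hence within $\eps$ of $\supp\mu$.
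\end{proof}

In the next lemma it is essential that the final number of atoms does not depend on $B$.

\begin{lemma}\label{lem:reduce}
Given $A,B\in\N$ and $\eps>0$, there is $r>0$ with the following property. Let $x\mapsto\mu_x$ be a continuous map from $K$ into $\PP_B$. Suppose that every point of $K$ has an open neighborhood $V$ such that $\bigcup_{x\in V}\supp\mu_x$ can be covered by $A$ balls of radius $r$. Then there is a continuous map $x\mapsto\mu'_x$ from $K$ into $\PP_{A^3}$ such that every atom of $\mu'_x$ is within $\eps$ of $\supp\mu_x$.
\end{lemma}

\begin{proof}
Take $\eta$ and $b$ from Lemma~\ref{lem:average}. Put $r=8^{-A^2}\eta$ and $R_k=8^kr$ for $1\le k\le A^2$. Call $\mu\in\PP_B$ \emph{$k$-separated} if no distance between two of its atoms belongs to $(R_k,3R_k)$. For such a measure, $d(u,v)\le R_k$ is an equivalence relation on $\supp\mu$. Its classes, which we call clusters, have diameter at most $\eta$. For $u\in\supp\mu$, let $\mu[u]$ be the normalized restriction of $\mu$ to the cluster of $u$, and set
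\[
 T_k\mu=\int\delta_{b(\mu[u])}\,d\mu(u).
\]

We check that $T_k$ is continuous on the set of $k$-separated measures. Let $\xi$ be a continuous function equal to $1$ on $[0,R_k]$ and to $0$ on $[3R_k,\infty)$. Then $\mu[u]$ is the normalization of $\xi(d(u,\cdot))\mu$. Suppose that $\mu^j\to\mu$, and write $\mu^j=\sum_{i=1}^Bt^j_i\delta_{u^j_i}$ with $t^j_i\ge0$ and $u^j_i\in\supp\mu^j$. Every subsequence has a further subsequence along which $t^j_i\to t_i$ and $u^j_i\to u_i$, so that $\mu=\sum_it_i\delta_{u_i}$. If $t_i>0$, the formula with $\xi$ gives $\mu^j[u^j_i]\to\mu[u_i]$. The other terms have mass tending to zero. Hence $T_k\mu^j\to T_k\mu$.

Now let $V$ be a neighborhood as in the statement, and let $F$ be the set of centres of the corresponding balls. There are fewer than $A^2$ positive distances between points of $F$. Thus one of the disjoint intervals $(R_k/2,4R_k)$ contains none of them. Since $2r\le R_k/2$, the measure $\mu_x$ is $k$-separated for all $x\in V$. It has at most $A$ clusters, because atoms in the same ball are equivalent.

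Consequently, $K$ has an open cover $(V_k)_{k=1}^{A^2}$ such that $x\mapsto T_k\mu_x$ is a continuous map from $V_k$ into $\PP_A$. Take a partition of unity $(\lambda_k)$ with closed supports contained in the sets $V_k$, and put $\mu'_x=\sum_k\lambda_k(x)T_k\mu_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Put $A_0=1$ and $r_{-1}=\eps_*/2$. For $n\ge0$, choose recursively $0<r_n\le r_{n-1}/2$ so that Lemma~\ref{lem:reduce} holds with
\[
 A=A_n,\qquad B=A_{n+1}^3,\qquad\eps=r_{n-1}/2,\qquad r=2r_n.
\]
Suppose that $(U_s)_{s\in S}$ is a thin cover. Choose points $\tilde s\in\varphi^{-1}(s)$ and a partition of unity $(c_s)$ with closed supports contained in the sets $U_s$. Put $\nu_x=\sum_sc_s(x)\delta_{\tilde s}$. If $s\notin S_{x_0}$, then $c_s$ vanishes near $x_0$. Thus every $x_0\in K$ has an open neighborhood $V$ such that
\begin{equation}\label{eq:local}
 \bigcup_{x\in V}\supp\nu_x\ \text{ can be covered by $A_n$ balls of radius $r_n$, for every $n\ge0$.}
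\end{equation}

By downward induction on $n$, we construct continuous maps $x\mapsto\mu^n_x$ from $K$ into $\PP_{A_n^3}$ such that every atom of $\mu^n_x$ is within $r_{n-1}$ of $\supp\nu_x$. We begin at an index $n$ with $A_n\ge|S|$, where we take $\mu^n_x=\nu_x$. Suppose that $\mu^{n+1}$ has been constructed. By \eqref{eq:local}, its supports are locally covered by $A_n$ balls of radius $2r_n$. Lemma~\ref{lem:reduce} then gives $\mu^n$, with atoms within $r_{n-1}/2+r_n\le r_{n-1}$ of $\supp\nu_x$.

Since $A_0=1$, we have $\mu^0_x=\delta_{h(x)}$ for a continuous map $h:K\to\Sp$. The point $\varphi(h(x))$ is within $r_{-1}$ of $S_x$, and so
\[
 d(\varphi(h(x)),x)\le r_{-1}+r_0\le\eps_*\qquad(x\in K).
\]
This contradicts Lemma~\ref{lem:dran}(b).
\end{proof}

\section{A logarithmic space of measures}\label{sec:log}

Put $\tau_0=1/2$. For $n\ge0$, choose recursively integers $N_n\ge n+2$ and numbers $\tau_{n+1}$ such that
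\begin{equation}\label{eq:tau}
 \frac{3\cdot2^{n+1}}{\log N_n}\le\frac{\tau_n}2,\qquad\tau_{n+1}=\frac{\tau_n}{4N_n}.
\end{equation}
Apply Theorem~\ref{thm:thin} to $A_n=2N_n$, $n\ge1$, to obtain $(r_n)_{n\ge0}$, and put $L_n=\sum_{j=0}^n4/r_j$. Let $E$ be the Banach space obtained by completing $\M$ under the norm
\[
 \norm\mu_E=\sup_{n\ge0}2^{-n}|\mu|_{L_n}.
\]
Every $f\in\LL(L_n)$ defines a functional on $E$ of norm at most $2^n$.

Let $Y$ consist of those $y\in E$ which can be written as $y=\sum_{i\ge1}m_i$, where each $m_i\in\M$ is supported on at most two points and
\[
 \sum_{i\ge1}(1+\log i)\norm{m_i}_E<\infty.
\]
We define $\norm y_Y$ as the infimum of these sums.

\begin{proposition}\label{prop:Y}
The space $Y$ is a separable infinite-dimensional quasi-Banach space whose dual separates points. It has an equivalent $p$-norm for every $p<1$. Moreover, $\M$ is dense in $Y$, and the map $\delta:K\to Y$, $x\mapsto\delta_x$, is continuous.
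\end{proposition}

\begin{proof}
We have $\norm y_E\le\norm y_Y$, so $\norm\cdot_Y$ is positive definite and $Y^*$ separates points. By \eqref{eq:weights}, the modulus of concavity is at most $1+\log2<2$, and there is an equivalent $p$-norm for every $p<1$.

Suppose that $\norm{y_k}_Y<4^{-k}$ for $k\ge1$, and choose decompositions which witness this. Place the $i$th term of the $k$th decomposition at position $2^{k-1}(2i-1)\le2^ki$. By \eqref{eq:weights}, the sum $\sum_{k\ge l}y_k$, formed in $E$, belongs to $Y$ and has quasi-norm at most $\sum_{k\ge l}(1+k)4^{-k}$. This proves completeness.

The partial sums of an admissible decomposition converge in $Y$, so $\M$ is dense. Finally,
\[
 \norm{\delta_x-\delta_y}_Y\le\sup_n2^{-n}\min\{2,L_nd(x,y)\},
\]
which tends to zero with $d(x,y)$. Separability follows.
\end{proof}

\begin{theorem}\label{thm:Y}
There is no $\M$-simple map $g:K\to Y$ such that $\norm{g(x)-\delta_x}_Y<1/2$ for all $x\in K$. In particular, $Y$ is not an absolute retract.
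\end{theorem}

\begin{proof}
Suppose that $g$ is such a map. All the measures $g(x)$ are supported in one finite set $S\subset K$. Choose $m\ge1$ such that $A_n\ge|S|$ for $n>m$. Say that $s\in S$ is \emph{$n$-heavy at $x$} if there is $f\in\LL(L_n)$ which vanishes outside the ball of radius $r_n$ about $s$ and satisfies $|g(x)(f)|>\tau_n$. The sets
\[
 U_s=\{x\in K:d(x,s)<r_0\text{ and $s$ is $n$-heavy at $x$ for }1\le n\le m\}
\]
are open. We shall reach a contradiction by proving that they form a thin cover.

Fix $x\in K$ and put $\mu=g(x)$. Since $\norm{\delta_x}_Y=1$, we have $\norm\mu_Y<3$. Take a decomposition $\mu=\sum_im_i$ which witnesses this, and let $F_n$ be the union of the supports of its first $N_n$ terms. Then $|F_n|\le2N_n$. By \eqref{eq:tau},
\begin{equation}\label{eq:concentration}
 |\mu(f)|\le2^{n+1}\sum_{i>N_n}\norm{m_i}_E\le\frac{\tau_n}2
 \qquad\text{if $f\in\LL(L_{n+1})$ vanishes on $F_n$.}
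\end{equation}
It follows that every point which is $n$-heavy at $x$ lies within $r_n$ of $F_n$. This gives the required bounds on $S_x$.

It remains to find $s$ with $x\in U_s$. We construct functions $f_0\ge f_1\ge\dots\ge0$ with $f_n\in\LL(L_n)$ and $|\mu(f_n)|>\tau_n$, such that $\{f_n>0\}$ has diameter at most $r_n$ for $n\ge1$. We can take $f_0=(1-d(x,\cdot)/r_0)^+$, because $|\mu(f_0)-1|\le\norm{\mu-\delta_x}_E<1/2$.

Given $f_n$, write $F_n=\{z_1,\dots,z_k\}$ and put
\[
 \psi_0=0,\qquad\psi_i=\max_{j\le i}\bigl(1-2d(z_j,\cdot)/r_{n+1}\bigr)^+\quad(1\le i\le k).
\]
In the identity
\[
 f_n=f_n(1-\psi_k)+\sum_{i=1}^kf_n(\psi_i-\psi_{i-1}),
\]
all the terms are nonnegative and belong to $\LL(L_{n+1})$. The first one vanishes on $F_n$. By \eqref{eq:concentration}, one of the others, which we call $f_{n+1}$, satisfies $|\mu(f_{n+1})|>\tau_n/(4N_n)=\tau_{n+1}$. It vanishes outside a ball of radius $r_{n+1}/2$. This completes the construction.

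Since $\mu(f_m)\ne0$, there is $s\in S$ with $f_m(s)>0$. Then $f_n(s)>0$ for all $n\le m$. Hence $d(x,s)<r_0$, and $f_n$ shows that $s$ is $n$-heavy at $x$ for $1\le n\le m$. Thus $x\in U_s$.

The last assertion of the theorem follows from Lemma~\ref{lem:simple}.
\end{proof}

\section{Chebyshev approximation and retracts}\label{sec:sg}

In this section $Y$ is an arbitrary separable infinite-dimensional quasi-Banach space whose dual separates points.

\begin{theorem}\label{thm:retract}
There is a quasi-Banach space $X\subset\ell_1$, with a permutation invariant quasi-norm, whose unit vectors form a normalized, $M$-bounded, semi-greedy Markushevich basis, and there are continuous maps $J:Y\to X$ and $\Omega:X\to Y$ such that $\Omega\circ J$ is the identity. If $Y$ has an equivalent $p$-norm for every $p<1$, then so does $X$.
\end{theorem}

We may assume that $\norm\cdot_Y$ is a $p$-norm. By the Lindel\"of property, countably many functionals separate the points of $Y$. Markushevich's biorthogonalization procedure \cite[Chapter~1]{HMVZ} is purely algebraic, and it provides a Markushevich basis $(y_j,y_j^*)$ of $Y$. We rescale it so that $\norm{y_j^*}\le2^{-j}$. Choose integers $0=l_0<l_1<\cdots$ such that the numbers $M_j=l_j-l_{j-1}$ satisfy
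\begin{equation}\label{eq:Mj}
 \sum_j\bigl(\norm{y_j}_Y/M_j\bigr)^p\le1.
\end{equation}
For a nonnegative $u\in\ell_1$, let $t_k(u)$ be the sum of the entries which remain after the $k$ largest are deleted. Define
\[
 \Phi_j(u)=\frac1{M_j}\sum_{l_{j-1}<l\le l_j}t_{2^l}(u),\qquad
 G_j(x)=\Phi_j(x^+)-\Phi_j(x^-)\quad(x\in\ell_1).
\]
Each $G_j$ is $1$-Lipschitz and permutation invariant, and $G_j(\lambda x)=\lambda G_j(x)$ for $\lambda\in\R$. Also, $G_j(e_n)=0$, and for $x\in c_{00}$ only finitely many $G_j(x)$ are nonzero.

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item[(a)] For $x,x'\in\ell_1$,
\[
 |G_j(x+x')-G_j(x)-G_j(x')|\le\frac2{M_j}(\norm x_1+\norm{x'}_1).
\]
\item[(b)] There is a continuous map $\Psi:\ell_1\to\ell_1$ such that $\Psi(c_{00})\subset c_{00}$ and $G_j(\Psi(b))=b_j$ for all $b\in\ell_1$ and $j\in\N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u,v\ge0$ we have $t_{2k}(u+v)\le t_k(u)+t_k(v)\le t_k(u+v)$. Summing over $k=2^l$ and telescoping gives
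\[
 0\le\Phi_j(u+v)-\Phi_j(u)-\Phi_j(v)\le\norm{u+v}_1/M_j.
\]
Consider the two decompositions
\[
 w=(x+x')^++x^-+(x')^-=(x+x')^-+x^++(x')^+.
\]
For each of them, the sum of the values of $\Phi_j$ at the three terms lies between $\Phi_j(w)-2\norm w_1/M_j$ and $\Phi_j(w)$. The difference of these two sums is the expression in (a), and $\norm w_1\le\norm x_1+\norm{x'}_1$.

For (b), put $a_i=b_i-b_{i+1}$, $n_i=2^{l_i}$, and
\[
 v(b)=\sum_i\frac1{n_i}\bigl(a_i^+\one_{[1,2n_i]}+a_i^-\one_{[1,n_i]}\bigr).
\]
This is a nonnegative nonincreasing sequence in $\ell_1$. It depends continuously on $b$, and it is finitely supported if $b$ is. Let $\Psi(b)$ have the entries of $v(b)$ in the odd positions and those of $-v(-b)$ in the even positions. Since $v(b)-v(-b)=\sum_ia_in_i^{-1}\one_{(n_i,2n_i]}$, for $l_{j-1}<l\le l_j$ we obtain
\[
 t_{2^l}(v(b))-t_{2^l}(v(-b))=\sum_{k>2^l}\bigl(v(b)-v(-b)\bigr)_k=\sum_{i\ge j}a_i=b_j.\qedhere
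\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Let $\widetilde X$ be the set of $x\in\ell_1$ for which there is $y\in Y$ with $y_j^*(y)=G_j(x)$ for all $j$. This vector is unique, and we denote it by $\Omega(x)$. Put
\[
 \norm x=\norm x_1+\norm{\Omega(x)}_Y.
\]
By \eqref{eq:Mj} and Lemma~\ref{lem:G}(a), the series
\[
 \Delta(x,x')=\sum_j\bigl(G_j(x+x')-G_j(x)-G_j(x')\bigr)y_j
\]
converges in $Y$, uniformly on bounded subsets of $\ell_1\times\ell_1$. Thus $\Delta$ is continuous, $\Delta(x,0)=0$, and $\norm{\Delta(x,x')}_Y\le2(\norm x_1+\norm{x'}_1)$. If $x,x'\in\widetilde X$, comparison of coefficients shows that $x+x'\in\widetilde X$ and
\begin{equation}\label{eq:Omega}
 \Omega(x+x')=\Omega(x)+\Omega(x')+\Delta(x,x').
\end{equation}
Hence $\widetilde X$ is a quasi-normed space containing $c_{00}$.

By \eqref{eq:Omega}, $\Omega(x')-\Omega(x)=\Omega(x'-x)+\Delta(x,x'-x)$. The continuity of $\Delta$ therefore gives
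\begin{equation}\label{eq:convergence}
 x^k\to x\text{ in }\widetilde X\iff x^k\to x\text{ in }\ell_1\text{ and }\Omega(x^k)\to\Omega(x)\text{ in }Y.
\end{equation}
If $(x^k)$ is Cauchy in $\widetilde X$, it converges in $\ell_1$ to some $x$, and the same identity shows that $(\Omega(x^k))$ is Cauchy in $Y$. Its limit has coefficients $G_j(x)$, since each $G_j$ is continuous. Thus $x\in\widetilde X$, and $\widetilde X$ is complete by \eqref{eq:convergence}.

Let $X$ be the closure of $c_{00}$ in $\widetilde X$. Permutations act isometrically on $X$, and the unit vectors form a Markushevich basis with $\norm{e_n}=\norm{e_n^*}=1$. Define $J(y)=\Psi\bigl((y_j^*(y))_j\bigr)$. By Lemma~\ref{lem:G}(b), $J(y)\in\widetilde X$ and $\Omega(J(y))=y$. Both $J$ and $\Omega$ are continuous by \eqref{eq:convergence}. As $J$ maps the dense subspace $\spn\{y_j\}$ into $c_{00}$, it maps $Y$ into $X$.

For semi-greediness we use the argument of \cite[Section~4]{Berna}. Let $A$ be a greedy set of $x\in X$, let $z\in c_{00}$ have support $B$ with $|B|\le|A|$, and put $u=x-z$. Choose an injection $\pi:B\setminus A\to A\setminus B$ and set
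\[
 w=\sum_{n\in B\setminus A}z_n(e_n-e_{\pi(n)}).
\]
Then $z-w$ is supported in $A$. The sequences $w^+$ and $w^-$ are rearrangements of each other, so $\Omega(w)=0$. For $n\in B\setminus A$,
\[
 |z_n|\le|u_n|+|x_n|\le|u_n|+|x_{\pi(n)}|=|u_n|+|u_{\pi(n)}|.
\]
Thus $\norm w=\norm w_1\le2\norm u_1$. If $\kappa$ is the modulus of concavity of $X$, it follows that
\[
 \norm{x-(z-w)}=\norm{u+w}\le3\kappa\norm{x-z}.
\]

Finally, suppose that $Y$ has an equivalent $q$-norm $\norm\cdot_{(q)}$, and choose $c$ with $\norm{\Delta(x,x')}_{(q)}\le c(\norm x_1+\norm{x'}_1)$. By \eqref{eq:Omega}, the equivalent quasi-norm $\norm x_1+\theta\norm{\Omega(x)}_{(q)}$ has modulus of concavity at most $3^{1/q-1}(1+c\theta)$. Taking $q$ close to $1$ and then $\theta$ small, we obtain the last assertion from the Aoki--Rolewicz theorem.
\end{proof}

\section{Quasi-greediness and topological type}\label{sec:qg}

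Let $(e_n)$ be a quasi-greedy basis of a quasi-Banach space $W$, which we equip with a $p$-norm. Put $\chi(s)=\min\{1,(s-1)^+\}$ and
\[
 T_t(a)=\sum_n\chi(|a_n|/t)\,a_ne_n\qquad(a\in c_0,\ t>0).
\]
Locally only finitely many terms are nonzero. Thus $(a,t)\mapsto T_t(a)$ is continuous from $c_0\times(0,\infty)$ into $W$.

\begin{lemma}\label{lem:soft}
If $y\to x$ in $W$ and $t\to0$, then $T_t(\widehat y)\to x$.
\end{lemma}

\begin{proof}
We first show that $\norm{T_t(\widehat y)}\le C\norm y$ for all $y$ and $t$. The sets $A=\{n:|e_n^*(y)|\ge2t\}$ and $B=\{n:|e_n^*(y)|>t\}$ are greedy sets of $y$. For $D\subset B$ put $u_D=\sum_{n\in D}\operatorname{sign}(e_n^*(y))e_n$. Binary expansion of the coefficients gives sets $D_k\subset B$ with
\[
 T_t(\widehat y)=P_Ay+2t\sum_{k\ge1}2^{-k}u_{D_k}.
\]
Each $D_k$ is a greedy set of $u_B$. By quasi-greediness and \eqref{eq:tqg}, the numbers $\norm{P_Ay}$ and $t\norm{u_{D_k}}$ are bounded by a fixed multiple of $\norm y$. The $p$-triangle inequality gives the claim.

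Now let $z$ be a linear combination of the vectors $e_n$, $n\in F$, with $F$ finite. The vector $T_t(\widehat y)-T_t(\widehat y-\widehat z)-z$ is a linear combination of the same vectors, with coefficients of modulus at most $4t$. Hence
\[
 \limsup_{y\to x,\ t\to0}\norm{T_t(\widehat y)-x}^p\le(C^p+1)\norm{x-z}^p,
\]
and the right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qg}]
Let $F$ be a nonempty closed subset of a metric space $(Q,\rho)$, and let $f:F\to W$ be continuous. By Dugundji's theorem, $q\mapsto\widehat{f(q)}$ extends to a continuous map $G:Q\to c_0$. For $q\in Q$ choose $q'\in F$ with $\rho(q,q')\le2\dist(q,F)$. For each $k\ge1$, the quantity
\[
 \omega_k(q)=\sup_{2^{-k}\le t\le1}\norm{T_t(G(q))-T_t(G(q'))}
\]
tends to zero as $q$ tends to any point of $F$. Hence there are open sets $O_1\supset O_2\supset\cdots$, with intersection $F$, such that $\omega_k<2^{-k}$ on $O_k$.

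Choose continuous functions $u_k:Q\to[0,1]$ equal to $0$ on $F$ and to $1$ outside $O_{k+1}$, and put $t(q)=\sum_k2^{-k}u_k(q)$. This function is continuous, vanishes exactly on $F$, and satisfies $2^{-k}\le t(q)\le1$ outside $O_{k+1}$. Extend $f$ by
\[
 f(q)=T_{t(q)}(G(q))\qquad(q\notin F).
\]
The extension is continuous on $Q\setminus F$. For $q\in O_k\setminus O_{k+1}$, the vector $f(q)$ is within $2^{-k}$ of $T_{t(q)}(\widehat{f(q')})$. If $q\notin F$ tends to $q_0\in F$, then $k\to\infty$, $t(q)\to0$ and $f(q')\to f(q_0)$. Lemma~\ref{lem:soft} gives $f(q)\to f(q_0)$. Thus $W$ is an absolute retract, and it is homeomorphic to $\ell_2$ by \cite{DT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:retract} to the space $Y$ of Proposition~\ref{prop:Y}. This gives $X$ and proves (1). Put $H=J(\delta(K))$. If (2) failed, there would be compositions $b_k\circ a_k$ converging to the identity uniformly on $H$. Since $H$ is compact and $\Omega$ is continuous, the maps
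\[
 (\Omega\circ b_k)\circ(a_k\circ J\circ\delta)
\]
would converge to $\delta$ uniformly on $K$. By Lemma~\ref{lem:simple}, $\delta$ would be a uniform limit of $\M$-simple maps, contrary to Theorem~\ref{thm:Y}.

The space $Y$ is homeomorphic to the retract $J(Y)$ of $X$ and is not an absolute retract. Hence $X$ is not an absolute retract either, and (3) follows from Dugundji's theorem.

The quasi-greedy case of (4) follows from (3) and Theorem~\ref{thm:qg}. Finally, suppose that $\Theta$ is a homeomorphism from $X$ onto a space with a Schauder basis. The partial sum projections $P_n$ converge to the identity uniformly on $\Theta(H)$, so the maps $\Theta^{-1}\circ P_n\circ\Theta$ contradict (2).
\end{proof}

\section{The compact convex set}\label{sec:convex}

We now look for a quasi-norm for which the whole set $\Q$ is totally bounded, while a measure close to $\delta_x$ still has atoms that are heavy at every scale. The tool is an almost additive way of discarding diffuse mass.

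A map $\Gamma:\M^+\to\M^+$ is an \emph{$\eps$-filter} if $\Gamma\delta_x=\delta_x$ for $x\in K$ and, for all $\nu,\nu'\in\M^+$, we have $\Gamma\nu\le\nu$ and
\[
 \Gamma(\nu+\nu')-\Gamma\nu-\Gamma\nu'\ \text{ is nonnegative and has mass at most }\eps\norm{\nu+\nu'}_1.
\]
Filters preserve order. By induction,
\begin{equation}\label{eq:multi}
 \Big\|\Gamma\Big(\sum_{i=1}^m\nu_i\Big)-\sum_{i=1}^m\Gamma\nu_i\Big\|_1\le(m-1)\eps\sum_{i=1}^m\norm{\nu_i}_1.
\end{equation}
If $\Lambda$ is an $\eps$-filter and $\Gamma$ is a $\gamma$-filter, then $\Lambda\Gamma$ is a $(2\eps+\gamma)$-filter. To see this, write $\Gamma(\nu+\nu')=\Gamma\nu+\Gamma\nu'+\xi$, apply \eqref{eq:multi} for $\Lambda$ to these three terms, and use $\Lambda\xi\le\xi$.

\begin{lemma}\label{lem:filter}
Let $\eps>0$. Every sufficiently large $A\in\N$ has the following property. For every $r>0$ there is an $\eps$-filter $\Lambda$ such that:
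\begin{enumerate}
\item[(a)] if $\nu\in\Q$, then $\supp\Lambda\nu$ can be covered by $A$ balls of radius $r$;
\item[(b)] for all $R\ge1$ and $L>0$ there is $L'>0$ such that
\[
 |\Lambda\nu-\Lambda\nu'|_L\le2AR\,|\nu-\nu'|_{L'}\qquad\text{whenever }\norm\nu_1,\norm{\nu'}_1\le R.
\]
\end{enumerate}
In particular, $\Lambda$ is continuous on the positive measures supported in any fixed finite set.
\end{lemma}

\begin{proof}
Take an integer $N\ge\max\{2,5/\eps\}$ and let $A\ge N^{N+1}$. For $1\le l\le N+1$ and $z\in K$, put $\rho_l=8^{l-N-1}r$ and
\[
 \beta_{l,z}=\min\{1,(2-d(z,\cdot)/\rho_l)^+\},\qquad
 \chi_l^\nu(z)=\min\{1,(N^l\nu(\beta_{l,z})-1)^+\}.
\]
Define
\[
 \chi^\nu=\frac1N\sum_{l=1}^N\chi_l^\nu,\qquad\Lambda\nu=\chi^\nu\nu.
\]
Clearly $0\le\Lambda\nu\le\nu$ and $\Lambda\delta_x=\delta_x$.

If $\chi^\nu_l(z)>0$, then $\nu(\beta_{l,z})>N^{-l}$. For points at mutual distance at least $4\rho_l$, the functions $\beta_{l,z}$ are positive on disjoint sets. A maximal family of such points shows that
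\begin{equation}\label{eq:packing}
 \{\chi^\nu_l>0\}\ \text{ can be covered by at most $N^l\norm\nu_1$ balls of radius $4\rho_l$.}
\end{equation}
This proves (a).

Let $\lambda=\nu+\nu'$ and $l\le N$, and cover $\{\chi^\lambda_l>0\}$ as in \eqref{eq:packing}. Suppose that one of the balls contains a point $z$ with $\chi^\nu_{l+1}(z)<1$. Since $\rho_{l+1}=8\rho_l$, the function $\beta_{l+1,z}$ equals $1$ on that ball. The ball therefore has $\nu$-measure less than $2N^{-l-1}$. The balls of this kind cover $\{\chi^\lambda_l>\chi^\nu_{l+1}\}$, and hence
\[
 \nu(\chi^\lambda_l)\le\nu(\chi^\nu_{l+1})+2\norm\lambda_1/N.
\]
Averaging over $l$ gives $\nu(\chi^\lambda-\chi^\nu)\le(\norm\nu_1+2\norm\lambda_1)/N$, and the same holds for $\nu'$. Thus the nonnegative measure
\[
 \Lambda\lambda-\Lambda\nu-\Lambda\nu'=(\chi^\lambda-\chi^\nu)\nu+(\chi^\lambda-\chi^{\nu'})\nu'
\]
has mass at most $5\norm\lambda_1/N$, and $\Lambda$ is an $\eps$-filter.

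For (b), put $L'=L+AR/\rho_1$. The function $\chi^\nu$ is $(AR/\rho_1)$-Lipschitz. Since $\beta_{l,z}\in\LL(L')$, we also have $\|\chi^\nu-\chi^{\nu'}\|_\infty\le A|\nu-\nu'|_{L'}$. For $f\in\LL(L)$ we conclude that
\[
 |(\Lambda\nu-\Lambda\nu')(f)|\le|(\nu-\nu')(f\chi^\nu)|+|\nu'(f(\chi^\nu-\chi^{\nu'}))|\le(1+AR)|\nu-\nu'|_{L'}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:linear}
Given $R\ge1$ and $t>0$, there is $\gamma>0$ such that every $\gamma$-filter $\Gamma$ satisfies
\[
 \Big\|\Gamma\Big(\lambda+\sum_ia_i\nu_i\Big)-\Gamma\lambda-\sum_ia_i\Gamma\nu_i\Big\|_1\le t
\]
whenever $\lambda\in\M^+$, $\norm\lambda_1\le R$, $\nu_i\in\Q$, and $(a_i)$ is a finitely supported nonnegative sequence with $\sum_ia_i(1+\log i)\le R$.
\end{lemma}

\begin{proof}
Choose integers $n\ge2$ and $q\ge1$ with $R/\log n+n/q\le t/4$. Put $m_i=\lfloor qa_i\rfloor$. Then $\sum_im_i\le qR$ and
\[
 \sum_i(a_i-m_i/q)\le n/q+\sum_{i>n}a_i\le t/4.
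\]
Write $\lambda+\sum_ia_i\nu_i$ as the sum of $\lambda$, of $m_i$ copies of $\nu_i/q$ for each $i$, and of a nonnegative remainder of mass at most $t/4$. By \eqref{eq:multi}, its image under $\Gamma$ differs from $\Gamma\lambda+\sum_im_i\Gamma(\nu_i/q)$ by at most $t/4+2R(qR+1)\gamma$. Again by \eqref{eq:multi}, $\norm{\Gamma\nu_i-q\Gamma(\nu_i/q)}_1\le q\gamma$. Hence $\sum_im_i\Gamma(\nu_i/q)$ differs from $\sum_ia_i\Gamma\nu_i$ by at most $t/4+qR\gamma$. It suffices to take $\gamma=t/(10qR^2)$.
\end{proof}

We now choose the parameters, and the order matters. Put $R_k=2^{k+1}$ and $t_1=1/2$. Given $t_k$, take $\gamma_k$ from Lemma~\ref{lem:linear} for $R_k$ and $t_k/4$, with $\gamma_k\le\gamma_{k-1}/2$ if $k\ge2$. Take $A_k\ge k$ from Lemma~\ref{lem:filter} for $\eps=\gamma_k/4$, and put
\[
 t_{k+1}=\frac{t_k}{8A_kR_k}.
\]
No radius has been used so far. We may therefore apply Theorem~\ref{thm:thin} to $(A_k)$ and obtain $(r_k)_{k\ge0}$. Let $\Lambda_k$ be the $(\gamma_k/4)$-filter given by Lemma~\ref{lem:filter} for $A_k$ and $r_k$. Put $L_1=1/r_0$, and let $L_{k+1}$ be the number $L'$ given by part (b) for $\Lambda_k$, $R_k$ and $L_k$.

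For $\nu\in\M^+$, the measures $\Lambda_k\Lambda_{k+1}\cdots\Lambda_m\nu$ decrease as $m$ increases. Denote their limit by $\Gamma_k\nu$. Since $2\sum_{j\ge k}\gamma_j/4\le\gamma_k$, the map $\Gamma_k$ is a $\gamma_k$-filter. By continuity of $\Lambda_k$, we have $\Gamma_k=\Lambda_k\Gamma_{k+1}$.

Let $\mathcal G$ be the set of all measures $2^k(\nu'-\nu)$, where $k\ge1$, $\nu,\nu'\in\Q$, and
\begin{equation}\label{eq:generators}
 |\Gamma_k\nu-\Gamma_k\nu'|_{L_k}\le2^{-k-2}t_k.
\end{equation}
This set is symmetric. It spans $\M$, because \eqref{eq:generators} holds when $\nu=0$ and $\nu'$ has small mass. For $\mu\in\M$, define
\[
 \norm\mu_Z=\inf\Big\{\sum_{i=1}^na_i(1+\log i):\ \mu=\sum_{i=1}^na_ig_i,\ n\in\N,\ a_i\ge0,\ g_i\in\mathcal G\Big\}.
\]
By \eqref{eq:weights}, dividing by the null space and completing gives a quasi-Banach space $Z$ with an equivalent $p$-norm for every $p<1$. Let $C$ be the closure in $Z$ of the image of $\Q$.

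\begin{proposition}\label{prop:compact}
The set $C$ is compact and convex, and the map $\delta:K\to C$ is continuous.
\end{proposition}

\begin{proof}
Convexity is clear. If \eqref{eq:generators} holds, then $\norm{\nu-\nu'}_Z\le2^{-k}$. The set $\Gamma_k(\Q)\subset\Q$ is totally bounded for $|\cdot|_{L_k}$, so $\Q$ is a finite union of sets in which every pair satisfies \eqref{eq:generators}. As $k$ is arbitrary, $\Q$ is totally bounded for $\norm\cdot_Z$, and $C$ is compact. Continuity follows from $|\Gamma_k\delta_x-\Gamma_k\delta_y|_{L_k}\le L_kd(x,y)$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\nu,\nu'\in\Q$ and $\norm{\nu-\nu'}_Z<1$, then $|\Gamma_1\nu-\Gamma_1\nu'|_{L_1}\le1/2$.
\end{proposition}

\begin{proof}
Write $\nu-\nu'=\sum_ia_i2^{k_i}(\nu'_i-\nu_i)$, where the sum is finite, $a_i\ge0$, $\sum_ia_i(1+\log i)<1$, and the pair $\nu_i,\nu'_i$ satisfies \eqref{eq:generators} for $k=k_i$. For $k\ge0$ put
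\[
 \lambda_k=\nu+\sum_{k_i\le k}a_i2^{k_i}\nu_i,\qquad
 \lambda'_k=\nu'+\sum_{k_i\le k}a_i2^{k_i}\nu'_i.
\]
These measures have mass at most $2^{k+1}$, and they coincide for large $k$. We prove by downward induction that
\begin{equation}\label{eq:induction}
 |\Gamma_k\lambda_{k-1}-\Gamma_k\lambda'_{k-1}|_{L_k}\le t_k\qquad(k\ge1).
\end{equation}
This is trivial for large $k$. Suppose that it holds for $k+1$. Since $\Gamma_k=\Lambda_k\Gamma_{k+1}$, Lemma~\ref{lem:filter}(b) gives
\[
 |\Gamma_k\lambda_k-\Gamma_k\lambda'_k|_{L_k}\le2A_kR_kt_{k+1}=t_k/4.
\]
By the choice of $\gamma_k$,
\[
 \Big\|\Gamma_k\lambda_k-\Gamma_k\lambda_{k-1}-\sum_{k_i=k}2^ka_i\Gamma_k\nu_i\Big\|_1\le t_k/4,
\]
and the same estimate holds for the primed measures. Finally, by \eqref{eq:generators},
\[
 \Big|\sum_{k_i=k}2^ka_i(\Gamma_k\nu_i-\Gamma_k\nu'_i)\Big|_{L_k}\le t_k/4.
\]
Adding these four estimates gives \eqref{eq:induction}. The case $k=1$ is the assertion.
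\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Suppose that $C$ is an absolute retract. By Proposition~\ref{prop:compact} and Lemma~\ref{lem:simple}, there is a $\Q$-simple map $g:K\to\Q$ such that $\norm{g(x)-\delta_x}_Z<1$ for all $x$. Its values are supported in one finite set $S\subset K$. Put $m=|S|$ and
\[
 U_s=\{x\in K:d(x,s)<r_0\text{ and }(\Lambda_1\cdots\Lambda_mg(x))(\{s\})>0\}\qquad(s\in S).
\]
These sets are open, because $g$ has continuous coefficients and the filters $\Lambda_k$ are continuous on the positive measures supported in $S$.

Fix $x\in K$, and let $f=(1-d(x,\cdot)/r_0)^+\in\LL(L_1)$. Since $\Gamma_1\delta_x=\delta_x$, Proposition~\ref{prop:lower} gives
\[
 (\Lambda_1\cdots\Lambda_mg(x))(f)\ge(\Gamma_1g(x))(f)\ge1/2.
\]
Thus $x$ belongs to some $U_s$. For $1\le n\le m$, the set $S_x$ is contained in the support of $\Lambda_n\cdots\Lambda_mg(x)$. By Lemma~\ref{lem:filter}(a), it can be covered by $A_n$ balls of radius $r_n$. For $n>m$ we have $A_n\ge|S|$. Hence $(U_s)$ is a thin cover, contrary to the choice of $(r_n)$.

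The Hilbert cube and nonempty finite-dimensional convex sets are absolute retracts, so the last assertion follows.
\end{proof}

\section{Further remarks}\label{sec:further}

\begin{remark}
In the space $X$, no continuous $m$-term method can replace the Chebyshev algorithm. Since $H$ is compact, $\sup_{x\in H}\sigma_m(x)\to0$, so the Chebyshev greedy errors tend to zero uniformly on $H$. Now let $g:H\to X$ be continuous, with $|\supp g(x)|\le m$ for all $x$. The set $g(H)$ is compact in $\ell_1$, and $\norm w\le\kappa^m\norm w_1$ when $|\supp w|\le m$. Hence $P_{\{1,\dots,n\}}\circ g\to g$ uniformly. By Theorem~\ref{thm:main}(2),
\[
 \sup_{x\in H}\norm{x-g(x)}\ge\eps_0/\kappa,
\]
however large $m$ is.
\end{remark}

\begin{remark}
The Bartle--Graves theorem on continuous right inverses fails for quasi-Banach spaces. For every $0<p<1$, the space $X$ is a quotient of $\ell_p$, as is every separable $p$-Banach space. A continuous right inverse of the quotient map would make $X$ homeomorphic to a retract of $\ell_p$. This is impossible, because $\ell_p$ is an absolute retract.
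\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:convex} excludes condition (c) of Lemma~\ref{lem:simple} for $\delta$, so $C$ is not even admissible in Klee's sense. Such a set cannot lie in a space with a Markushevich basis. The coordinate functionals would embed it affinely and homeomorphically in $\R^\N$, where Dugundji's theorem applies. Thus Theorems~\ref{thm:main} and~\ref{thm:convex} necessarily concern different spaces.
\end{remark}

\begin{remark}\label{rem:complex}
Complex examples are obtained by complexification, with the quasi-norm $\sup_{|\zeta|=1}\norm{\operatorname{Re}(\zeta z)}$. For $X$, this quasi-norm dominates $\norm z_1/2$, and it is at most $\norm w_1$ on the vectors $w$ used in the proof of Theorem~\ref{thm:retract}. The basis therefore remains semi-greedy. The topological conclusions persist because the real space is a retract of its complexification. The proof of Theorem~\ref{thm:qg} applies to complex spaces without change.
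\end{remark}

\end{document}
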